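\documentclass[reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{propn}{Proposition}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\propref}[1]{Proposition~\ref{#1}}
\newcommand{\corref}[1]{Corollary~\ref{#1}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\len}[1]{\Vert #1\Vert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}

\numberwithin{equation}{section}

\begin{document}

\title{The Number of Finite Groups of Bounded Rank}
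\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all sufficiently large $r$, an asymptotic formula is obtained for the
number of groups of order at most $x$ in which every section of prime exponent
$p$ has order at most $p^r$. This number is asymptotic to
$C_r\,x^{r(r-3)/4+1/(2r)}$. The proof also gives the exact exponential growth
rate of the number of $p$-groups of Pr\"ufer rank at most $r$, for every prime
$p$.
\end{abstract}

\maketitle

\section{Introduction}

\begin{defn}
The {\bf $\omega$-rank} $\omega(G)$ of a finite group $G$ is the least $r$ such
that, for each prime $p$, every section of $G$ of exponent $p$ has order at
most $p^r$. The (Pr\"ufer) {\bf rank} of $G$ is the least $r$ such that every
subgroup of $G$ has $r$ generators.
\end{defn}

The rank of a $p$-group $P$ is at most $\omega(P)$. If $P$ is regular then
$\omega(P)$ is P.\ Hall's invariant $\log_p|P:P^p|$, the number of type
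invariants of $P$. By the theorems of \cite{hall1,hall2}, when $p>r$ we have
$\omega(P)\leq r$ exactly when $P$ is a product of $r$ cyclic subgroups.

Sanders \cite{sanders} counted the groups of order $p^n$ and fixed coexponent
$f<p-1$. These are regular, all but one of their type invariants are bounded,
and he showed by Lie ring methods that their number is eventually independent
of $n$. Here we bound only the number of type invariants. We allow every prime,
and we drop the assumption that the group is nilpotent.

With no bound on the rank, there are $p^{2n^3/27+o(n^3)}$ groups of order $p^n$
by Higman \cite{higman} and Sims \cite{sims}, and Pyber \cite{pyber} extended
the upper bound to arbitrary orders (see \cite{bnv}). Su and Xia \cite{suxia}
and Li and Qiao \cite{liqiao} have recently sharpened these estimates, and shown
that almost all finite groups are $2$-groups of class two. For nilpotent groups
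with a fixed class and a fixed number of generators, du Sautoy \cite{dusautoy}
proved that an asymptotic formula exists, with unspecified exponents. None of
these results gives the order of growth when the rank is bounded. Our main
theorem gives an asymptotic formula in that case. Throughout we write
\[
\alpha=\frac{r(r-3)}{4},\qquad \sigma=\alpha+\frac1{2r},
\]
and $r_0$ denotes a sufficiently large absolute constant.

\begin{thm}
\label{main}
For each $r\geq r_0$ there is a constant $C_r>0$ such that the number of
isomorphism classes of groups $G$ with $|G|\leq x$ and $\omega(G)\leq r$ is
\[
(C_r+o(1))\,x^{\sigma}\qquad(x\rightarrow\infty).
\]
The proportion of these groups which are nilpotent tends to a positive limit,
and so does the proportion which are insoluble.
\end{thm}

The exponent comes from the following count of $p$-groups. It shows in
particular that the $2$-groups have density zero in \thmref{main}, in contrast
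with \cite{liqiao,suxia}.

\begin{thm}
\label{pgroups}
Let $r\geq r_0$. For every prime $p$ and every $n\geq2$, the number of
isomorphism classes of groups of order $p^n$ and rank at most $r$ is
\[
p^{\alpha n+O(\log^4n)},
\]
where the implied constant depends only on $r$. As $n\rightarrow\infty$, almost
all of these groups $P$ have characteristic subgroups $Y\leq X$ such that $X/Y$
has class at most $2$ and $|P:X|\,|Y|\leq p^{O(\log^4n)}$. Both statements also
hold with $\omega$-rank in place of rank.
\end{thm}

The main step is an estimate for Lie rings which is sharp up to an absolute
constant factor.

\begin{thm}
\label{lie}
There is an absolute constant $C$ such that, for $r\geq r_0$ and all $p$ and
$n$, there are at most $Cp^{\alpha n}$ isomorphism classes of Lie rings of order
$p^n$ and additive rank at most $r$. There are at least $p^{\alpha n}$ if $2r$
divides $n$.
\end{thm}

We prove the theorems in reverse order. The lower bounds follow Higman's method.
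The idea that a small subring controls the bracket on the derived subring is
Sims's. Average orders of automorphism groups were used for sharp enumeration
over $\F_p$ in \cite{blqr} and \cite{suxia}, and we need an analogue over
$\Z/p^h\Z$. The count of groups with given Sylow subgroups is modelled on
Pyber's, and only this last part depends on the classification of finite simple
groups.

Some restriction on $r$ is necessary, since $\alpha<0$ for $r=1,2$, but the
value of $r_0$ given by our argument is very large. We have not proved the
analogue of \thmref{main} for the Pr\"ufer rank.

\section{Lie rings of bounded rank and the proof of \thmref{lie}}

From now on $r\geq r_0$. We write $\len{X}=\log_p|X|$, and use the same notation
for indices. If $X$ is an Abelian $p$-group of rank at most $r$, then
$\mu_1(X)\geq\cdots\geq\mu_r(X)\geq0$ are its type invariants, and $\omega_j(X)$
is the number of them which are at least $j$. Recall that $\omega_j$ does not
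increase on passing to a section, and that
\[
\len{\Hom(\textstyle\bigwedge^2X,Y)}=\displaystyle\sum_{j\geq1}
\binom{\omega_j(X)}2\omega_j(Y).
\]
The Lie rings in this section have $p$-power order and additive rank at most
$r$, and need not be nilpotent. We write $L'=[L,L]$.

Let $F=\Z_p^r$, with basis $e_1,\ldots,e_r$. A {\bf marked} Lie ring is a
sublattice $F_3$ of finite index in $F$ together with a Lie bracket on $F/F_3$.
Any two epimorphisms from $F$ onto a finite group differ by an element of
$\Gamma=\GL_r(\Z_p)$. So the isomorphism classes are the $\Gamma$-orbits of
marked rings, and each automorphism of a marked ring lifts to its stabilizer in
$\Gamma$.

For lattices $X,Y$ put $d(X,Y)=\len{X+Y:X\cap Y}$. This is the path metric of
the graph whose edges are the inclusions of index $p$. Hence at most $p^{2rt}$
lattices in $\Q_p^r$ lie within distance $t$ of a given one.

\subsection{Robust Lie rings.}
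For a Lie ring $N$ put $a_j=\omega_j(N/N')$ and $b_j=\omega_j(N')$. Let $h=h(N)$
be the number of $j$ with $a_j+b_j>r$, and define
\begin{align*}
\Delta(N)&=\sum_j\min(a_j+b_j,\,2r-a_j-b_j)\\
&=\sum_{i=1}^r\bigl(|\mu_i(N/N')-h|+|\mu_i(N')-h|\bigr).
\end{align*}
If $a=rx$ and $b=ry$ lie in $[0,r]$, then
\[
\frac{r(r-1)}4(a+b)-\binom a2b\geq\frac{r^2(r-1)}4(x+y-2xy)
\geq\frac{r^2(r-1)}8\min(x+y,\,2-x-y).
\]
Summing over $j$ gives
\begin{equation}
\label{deficit}
\sum_j\binom{a_j}2b_j\leq\frac{r(r-1)}4\len N-\frac{r(r-1)}8\Delta(N).
\end{equation}

Put $K=10^{-9}r$. We call $N$ {\bf robust} if $\len{N':M'}\leq K\len{N:M}$ for
every subring $M$ of $N$. Let $s=\lfloor r/400\rfloor$ and $k=4s$.

\begin{lem}
\label{sample}
Let $N$ be robust. For at least a quarter of the marked rings isomorphic to $N$,
the additive span $H$ of the images of $e_1,\ldots,e_k$ satisfies
\[
[H,H]=N'\quad\mbox{and}\quad\omega_j(N/(H+N'))\leq\max(a_j-k,0)\quad(j\geq1).
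\]
\end{lem}

\begin{proof}
First let $H$ be spanned by $k$ independent uniform elements of $N$. Write
$N/N'=B_1\oplus B_2$, where $B_1$ is the sum of the $k$ largest cyclic factors.
With probability at least $\prod_{i\geq1}(1-2^{-i})>0.28$, the group $H$
projects onto $B_1$. Then $N/(H+N')$ is a quotient of $B_2$, and the second
condition holds.

Identify $\Hom(N',\F_p)$ with a space of alternating forms on $N/pN$, by
composing with the bracket. Its dimension is at most $r$, and the first
condition says that no non-zero member vanishes on $H\times H$. A form of rank
at least $m$ vanishes on all pairs $(x_i,y_j)$, for random
$x_1,\ldots,x_s,y_1,\ldots,y_s$, with probability at most $p^{m^2-ms}$. To see
this, map the quotient by the radical onto $\F_p^m$. The images of the $x_i$
span a given subspace $W$ with probability at most $(|W|/p^m)^s$. The $y_j$ are
then orthogonal to the $x_i$ with probability at most $|W|^{-s}$, and there are
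at most $p^{m^2}$ subspaces $W$.

Let $Y$ be the space of our forms which vanish on the span of the first $2s$
random elements. Taking $m=1000$, we see that with probability at least
$1-p^{-r}$ every member of $Y$ has rank less than $1000$. Suppose this is so,
and let $\chi\in Y$ have the greatest rank $\rho>0$. Its radical $N_1$ has index
$p^\rho$ in $N$, and is a subring by the Jacobi identity. If some $\chi'\in Y$
were non-degenerate on a $\rho$-dimensional subspace $U$ of $N_1/pN$, then
$N/pN=U\oplus{\rm rad}\,\chi'$, and $\chi+\chi'$ would have rank $2\rho$. So the
greatest rank drops on restriction to $N_1$. Repeating this, we reach a subring
$M$ of index at most $p^{10^6}$ on which all of $Y$ vanishes. Robustness gives
\[
\dim Y\leq\len{N':M'}\leq r/1000.
\]
Taking $m=1$, the probability that a non-zero member of $Y$ also vanishes on the
span of the last $2s$ elements is at most $p^{r/1000+1-s}$.

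Finally, the first $k$ columns of a random element of $\Gamma$ are distributed
as $k$ independent elements of $F$, conditioned to be linearly independent
modulo $p$. That event has probability at least $1-p^{k-r}$. The lemma follows
because $r$ is large.
\end{proof}

\begin{lem}
\label{robust}
The number of marked robust Lie rings of order $p^n$ with given $h$ and $\Delta$
is at most $4p^{r(r-1)n/4-r^2\Delta/10}$.
\end{lem}

\begin{proof}
We count those satisfying the conclusion of \lemref{sample}. Write $N=F/F_3$ and
$N'=F_2/F_3$. Then $d(F_2,p^hF)+d(F_3,p^hF_2)=\Delta$, so there are at most
$p^{4r\Delta}$ choices for these lattices.

Put $\psi(a)=\binom a2-\binom{\max(a-k,0)}2$. The brackets $[e_i,e_j]$ with
$i\leq k$ can be chosen in at most $|N'|^{\psi(r)}$ ways. Since
$\ad[x,y]=[\ad x,\ad y]$, they determine $\ad z$ for every $z\in H+N'$. So they
determine the bracket up to an element of $\Hom(\bigwedge^2(N/(H+N')),N')$. Now
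$\psi(r)-\psi(a)\leq k(r-a)$, and so the logarithm of the number of brackets is
at most
\[
\sum_j\binom{a_j}2b_j+k\sum_jb_j(r-a_j)\leq\sum_j\binom{a_j}2b_j+kr\Delta.
\]
The result follows from \eqref{deficit}, since $k\leq r/100$.
\end{proof}

Now let $L$ be any Lie ring, and choose a subring $N$ which maximizes
$\len{L':N'}-K\len{L:N}$. Then $N$ is robust. We fix one such choice for each
isomorphism class, and put
\[
v=\len{L:N},\qquad h=h(N),\qquad\Delta=\Delta(N),\qquad
\delta=\delta(L)=v+\Delta.
\]

\begin{lem}
\label{breadth}
There is $z\in L$ with $\len{[z,L]+N':N'}\geq10^{-15}\sqrt r\,v$.
\end{lem}

\begin{proof}
We may assume $v>0$. The group $Q=L'/N'$ has rank at most $r$ and exponent at
most $p^{2v}$, and $\len Q\geq Kv$. Its cyclic factors of order less than
$p^{Kv/2r}$ contribute at most $Kv/2$ to $\len Q$. So the sum $Q_1$ of the other
factors has rank at least $K/4$.

The bracket induces an alternating map from $L/pL$ to $Q_1/pQ_1$ whose values
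span. This is the commutator map of a central extension of $L/pL$ by $Q_1/pQ_1$.
By Vaughan-Lee's theorem \cite{vl}, a $p$-group whose conjugacy classes have
size at most $p^b$ has derived group of order at most $p^{b(b+1)/2}$. So for
some $z$ the image of $[z,L]$ in $Q_1/pQ_1$ has dimension $b\geq\sqrt{K/4}$. Its
image in $Q_1$ then has order at least $p^{bKv/2r}$.
\end{proof}

\subsection{Brackets with a given derivation or automorphism.}
Let $\epsilon\in\{0,1\}$, and let $u\in\End(F)$ be such that $1+\epsilon u$ is
invertible. Define an endomorphism $\Phi_u$ of $\cH=\Hom(\bigwedge^2F,F)$ by
\[
(\Phi_u\beta)(x,y)=u\beta(x,y)-\beta(ux,y)-\beta(x,uy)-\epsilon\beta(ux,uy).
\]
The equation $\Phi_u\beta=0$ says that $u$ is a derivation if $\epsilon=0$, and
that $1+u$ is an automorphism if $\epsilon=1$. Put $V=F/p^hF$ and
$t(u)=\len{uV}$. By choosing first the kernel and then the induced map, we see
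that
\begin{equation}
\label{few}
\mbox{at most $p^{2rt}$ endomorphisms of $V$ have image of order $p^t$.}
\end{equation}

\begin{lem}
\label{loss}
The image of $\Phi_u$ on $\cH/p^h\cH$ has order at least $p^{r^2t(u)/11}$.
\end{lem}

\begin{proof}
Let this order be $p^S$. Extend scalars to the integers of a finite extension of
$\Q_p$ over which $u$ is triangular, with diagonal entries
$\lambda_1,\ldots,\lambda_r$. Normalize lengths and the valuation so that they
agree with those over $\Z_p$. Put $\langle a\rangle=\max(h-{\rm val}(a),0)$,
which is subadditive in $a$, and put
$\lambda_{ij}=\lambda_i+\lambda_j+\epsilon\lambda_i\lambda_j$.

The image of a block triangular map has length at least the sum of the lengths
of the images of its diagonal blocks. The map $\Phi_u$ is block triangular, with
diagonal blocks $u-\lambda_{ij}$ for $i<j$. Therefore
\[
S\geq\sum_{i<j}\bigl(t(u)-r\langle\lambda_{ij}\rangle\bigr)
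\qquad\mbox{and}\qquad
S\geq\sum_{i<j}\sum_l\langle\lambda_{ij}-\lambda_l\rangle=r\binom r2\eta,
\]
where $\eta$ is the mean of $\langle\lambda_{ij}-\lambda_l\rangle$ over all
$i\neq j$ and all $l$.

By the triangle inequality, the mean of $\langle\lambda_i-\lambda_l\rangle$ over
all $i,l$ is at most $2\eta$. As $1+\epsilon\lambda_i$ is a unit, we have
$\langle\lambda_j\rangle=\langle\lambda_{ij}-\lambda_i\rangle$, so this has mean
at most $3\eta$. Hence $\langle\lambda_{ij}\rangle$ has mean at most $4\eta$. It
follows that $S\geq\binom r2t(u)-4S$, which suffices.
\end{proof}

Fix $n,v,h,\Delta$, and let $\cX$ be the set of marked Lie rings of order $p^n$
with these invariants. Put $w=r(r-1)n/4$. Each member of $\cX$ has a
{\bf frame} $F\supseteq F_1\supseteq F_2\supseteq F_3$, where $L=F/F_3$,
$N=F_1/F_3$ and $N'=F_2/F_3$. We have $d(F,F_1)=v$ and
$d(F_2,p^hF_1)+d(F_3,p^hF_2)=\Delta$. So there are at most $p^{4r\delta}$
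frames, and
\begin{equation}
\label{near}
d(F_2,p^hF)\leq\delta,\qquad d(F_3,p^{2h}F)\leq\delta,\qquad|n-2rh|\leq\delta.
\end{equation}
If $\beta\in\cH$ lifts the bracket, then $p^{2v}\beta$ takes values in $F_2$.
Hence
\begin{equation}
\label{deep}
\beta\in p^{h-3\delta}\cH,\qquad p^{7\delta}[L',L]=0.
\end{equation}
Since $\len{\bigwedge^2F:\bigwedge^2F_1}=(r-1)v$, an alternating map from $F_1$
to an Abelian $p$-group of rank at most $r$ has at most $p^{r^2v}$ extensions to
$F$.

\begin{lem}
\label{fixed}
Fix a frame, and fix $u$ as above with $uF_3\subseteq F_3$. The equation
$\Phi_u\beta=0$ holds on $F/F_3$ for at most $p^{w+3r^2\delta-r^2t(u)/11}$
members of $\cX$ with this frame.
\end{lem}

\begin{proof}
Write $\cH(X)=\Hom(\bigwedge^2F,X)$. The brackets in question lie in the
additive group of alternating maps $F\times F\rightarrow F/F_3$ which send
$F_1\times F_1$ into $F_2/F_3$. This group contains $\cH(F_2)/\cH(F_3)$ with
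index at most $p^{r^2v}$, and
\[
\len{\cH(F_2)/\cH(F_3)}\leq\binom r2(rh+\Delta)\leq w+r^2\delta.
\]
The image of this subgroup under $\Phi_u$ is
$(\Phi_u\cH(F_2)+\cH(F_3))/\cH(F_3)$. Moving either lattice by distance $1$
changes the order of this quotient by a factor of at most $p$. By \eqref{near},
we may replace the two lattices by $p^h\cH$ and $p^{2h}\cH$ at the cost of a
factor $p^{r^2\delta}$. Now apply \lemref{loss}.
\end{proof}

\begin{lem}
\label{total}
We have $|\cX|\leq4p^{w-r^2\delta/40}$.
\end{lem}

\begin{proof}
Choose $F_1$, then the marked ring $N$ on $F_1$, and then the extension of its
bracket to $F$. \lemref{robust} gives $|\cX|\leq4p^{w-r^2\Delta/10+2r^2v}$. This
is enough when $v\leq\delta/30$.

Suppose $v>\delta/30$. For a member of $\cX$, let $u$ lift the derivation
$\ad z$ of \lemref{breadth}. By \eqref{near},
\[
t(u)\geq t_0:=10^{-15}\sqrt r\,v-\delta.
\]
By \eqref{near} and \eqref{deep}, the equation $\Phi_u\beta=0$ on $F/F_3$ (with
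$\epsilon=0$) depends only on $u$ modulo $p^{h+4\delta}$. By \eqref{few}, at
most $p^{2rt+4r^2\delta}$ such residues have $t(u)=t$. So \lemref{fixed} gives
\[
|\cX|\leq\sum_{t\geq t_0}p^{w+8r^2\delta+2rt-r^2t/11}.
\]
For large $r$ we have $t_0\geq120\delta$, and the bound follows.
\end{proof}

\subsection{Isomorphism classes.}
Let $\tau(L)$ be the greatest value of $\len{(\gamma-1)L}$, where $\gamma$ runs
over the automorphisms of $L$ of order prime to $p$. We prove the upper bound of
\thmref{lie} in the following weighted form.

\begin{propn}
\label{weighted}
Let $c=10^{-4}$. There is an absolute constant $C$ such that
\[
\sum_Lp^{\,cr^2(\delta(L)+\tau(L))}\leq Cp^{\alpha n},
\]
where $L$ runs over the isomorphism classes of Lie rings of order $p^n$ and
additive rank at most $r$.
\end{propn}

\begin{proof}
Let ${\rm fix}(g)$ be the number of members of $\cX$ fixed by $g\in\Gamma$.
\lemref{fixed}, with $\epsilon=1$, gives
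${\rm fix}(g)\leq p^{w+4r^2\delta-r^2t(g-1)/11}$. Also
${\rm fix}(g)\leq|\cX|$. Taking the geometric mean of the first bound and that
of \lemref{total}, with weights $1/200$ and $199/200$, we get
\begin{equation}
\label{mean}
{\rm fix}(g)\leq4p^{w-r^2\delta/250-r^2t(g-1)/2200}.
\end{equation}

Let $L\in\cX$ have stabilizer $\Gamma_L$, and let $g_0\in\Gamma_L$ lift an
automorphism $\gamma$ attaining $\tau=\tau(L)$. The group $(\gamma-1)L$ is a
direct summand of $L$, and $\sum_i|\mu_i(L)-2h|\leq\delta$ by \eqref{near}. So
its image in $L/p^hL$ has order at least $p^{(\tau-\delta)/2}$, and hence
$t(g_0-1)\geq(\tau-\delta)/2$. Now $t(g_0-1)\leq t(g_0g-1)+t(g-1)$ for all $g$.
Therefore $\tau\leq\delta+4t(g-1)$ on at least half of $\Gamma_L$.

The Haar measure of $\Gamma_L$ is the reciprocal of the length of the orbit of
$L$. So the orbits in $\cX$ contribute at most
\[
2\int_\Gamma p^{\,2cr^2\delta+4cr^2t(g-1)}\,{\rm fix}(g)\,dg
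\]
to our sum. Each residue class modulo $p^h$ has measure at most $4p^{-r^2h}$ in
$\Gamma$. Since $4c<1/2200$, it follows from \eqref{few} and \eqref{mean} that
the contribution is at most $64p^{w-r^2h-r^2\delta/300}$. By \eqref{near} we
have $w-r^2h\leq\alpha n+r\delta/2$. For given $n$ and $\delta$ there are at
most $(\delta+1)^2$ triples $(v,h,\Delta)$. Summing over $\delta$ completes the
proof.
\end{proof}

Suppose $n=2rh$. For every $\beta\in\Hom(\bigwedge^2V,V)$, the map $p^h\beta$ is
a Lie bracket on $F/p^{2h}F$, because all double brackets vanish. The
isomorphism classes of these rings are the orbits of $\GL(V)$ on
$\Hom(\bigwedge^2V,V)$. There are at least
$p^{hr\binom r2-hr^2}=p^{\alpha n}$ orbits, which finishes the proof of
\thmref{lie}.

By \eqref{near}, every ring with $\delta(L)=0$ is of this form. For $h=1$, the
orbit-counting lemma, \lemref{loss} and \eqref{few} bound the number of orbits
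by
\begin{equation}
\label{first}
\frac{p^{r\binom r2}}{|\GL_r(p)|}\sum_{t\geq0}p^{2rt-r^2t/11}
=p^{2r\alpha}\bigl(1+O(1/p)\bigr).
\end{equation}

\section{A Lie ring section and the proof of \thmref{pgroups}}

In this section $P$ has order $p^n$, with $n\geq2$, and rank at most $r$.
Implied constants depend only on $r$ unless we say otherwise. The derived length
of $P$ is $O(\log n)$, so every section of $P$ has a subnormal series with
$O(\log n)$ cyclic factors. In particular, every section has a presentation with
$O(\log^2n)$ relations.

\begin{lem}
\label{extensions}
\begin{enumerate}
\item There are at most $p^{O(\log^2n)}$ central extensions with kernel $C_p$
and quotient $P$.
\item Let $Q$ be a finite group. Up to isomorphism over $Q$, there are at most
$p^{O(\log n)}$ extensions with kernel isomorphic to $P$ and quotient $Q$. Here
the constant depends also on the number of generators of $Q$ and on
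$v=\log_p|Q|_p$.
\end{enumerate}
\end{lem}

\begin{proof}
Part 1 follows from the bound on the number of relations.

For part 2, let $P=P_1\geq P_2\geq\cdots$ be the lower exponent-$p$ central
series, and let $A_i$ be the group of automorphisms trivial on $P/P_{i+1}$. Then
$A_i$ is trivial on each $P_j/P_{j+i}$. So evaluation on $r$ generators embeds
$A_i/A_{2i}$ in the Abelian group $(P_{i+1}/P_{2i+1})^r$. Thus $\Out(P)$ has a
normal series whose top factor lies in $\GL_r(p)$, and whose other $O(\log n)$
factors are Abelian $p$-groups of rank at most $r^2$.

If a $Q$-module $Z$ is a $p$-group of rank $\rho$, then
$|H^j(Q,Z)|\leq p^{\rho v^j}$ for $j=1,2$. This follows by restricting to a
Sylow subgroup and using induction on $v$ in the Hochschild--Serre spectral
sequence. The case $j=1$ bounds the number of conjugacy classes of homomorphisms
$Q\rightarrow\Out(P)$, one factor at a time. The case $j=2$, with $Z=Z(P)$,
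bounds the number of extensions for each homomorphism.
\end{proof}

The class of $P$ is not bounded in terms of $r$, so the correspondence of
\cite{lazard} need not apply to $P$. We show that a version of it applies to a
large section.

Put $\bp=p$ for odd $p$, and $\bp=4$ for $p=2$. The terms of degree $m$ in the
Campbell--Hausdorff series are combinations of Lie monomials whose coefficients
have valuation at least $-(m-1)/(p-1)$ (see \cite[Chapter 6]{ddms}). Hence
\[
x*y=\bp^{-1}\log(e^{\bp x}e^{\bp y})
\]
defines a group on every Lie ring which is a finitely generated $\Z_p$-module.
This construction is functorial, and $x*y\equiv x+y$ modulo $p$.

\begin{propn}
\label{section}
Let $q=\bp\,p^{\lfloor\log_pn\rfloor}$. There are characteristic subgroups
$Y\leq X$ of $P$ with $P^q\leq X$ and $Y^q=1$, and a Lie ring $L(P)$ on the set
$X/Y$, such that $X/Y=(L(P),*)$. The ring $L(P)$ has additive rank at most $r$,
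and its operations are preserved by $\Aut(P)$. Moreover
$\len{P:X}+\len Y=O(\log^2n)$.
\end{propn}

\begin{proof}
For a finite set $S$, let ${\mathcal A}_S$ be the free associative
$\Z_p$-algebra on symbols $T_s$ $(s\in S)$, truncated above degree $n$. By the
theorems of Magnus and Witt, the elements $1+T_s$ generate a free nilpotent
pro-$p$ group $E_S$ of class $n$. Their logarithms generate a free nilpotent Lie
algebra ${\mathcal L}_S$ over $\Q_p$. The lowest term of an element of
$\exp({\mathcal L}_S)\cap{\mathcal A}_S$, after the constant $1$, is a Lie
polynomial with integral coefficients. By Witt's theorem it is also the lowest
term of an element of $E_S$. Dividing by that element and repeating, we find
that
\begin{equation}
\label{integral}
\exp({\mathcal L}_S)\cap{\mathcal A}_S=E_S.
\end{equation}

Let $R$ be the kernel of the natural map $E_P\rightarrow P$. Choose a finite
$\Aut(P)$-invariant subset $R_0$ of $R$ whose logarithms span the same
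$\Z_p$-module as $\log R$. Let $S$ be the disjoint union of $P$ and $R_0$. The
evident homomorphism $E_S\rightarrow E_P$ corresponds to a Lie homomorphism
$\theta:{\mathcal L}_S\rightarrow{\mathcal L}_P$. Let ${\mathcal J}$ be the
ideal of ${\mathcal A}_S$ generated by the $T_s$ with $s\in R_0$, and put
\[
{\mathfrak a}=\theta({\mathcal L}_S\cap{\mathcal A}_S),\qquad
{\mathfrak b}=\theta({\mathcal L}_S\cap{\mathcal J}),\qquad
{\mathfrak c}=\{x\in{\mathfrak a}:qx\in{\mathfrak b}\}.
\]
Then ${\mathfrak b}$ and ${\mathfrak c}$ are ideals of the Lie ring
${\mathfrak a}$.

By \eqref{integral}, the map $\phi:x\mapsto\exp(\bp x)R$ is a homomorphism from
$({\mathfrak a},*)$ to $P$. It kills ${\mathfrak b}$, since
$E_S\cap(1+{\mathcal J})$ is the closed normal subgroup generated by the
generators indexed by $R_0$. The elements $(q/\bp)\log(1+T_s)$ have integral
coefficients. Taking $s\in P$ shows that $X=\phi({\mathfrak a})$ contains $P^q$.
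Taking $s\in R_0$ shows that $(q/\bp)\log R\subseteq{\mathfrak b}$, and so
$\ker\phi\subseteq{\mathfrak c}$.

Put $Y=\phi({\mathfrak c})$ and $L(P)={\mathfrak a}/{\mathfrak c}$. Then
$Y^q=1$ and $X/Y\cong(L(P),*)$, and the whole construction is equivariant under
$\Aut(P)$. The group $L(P)/pL(P)$ is an elementary Abelian section of $P$, so it
has rank at most $r$. The last assertion follows from the cyclic series
mentioned above, since $\log_pq=O(\log n)$.
\end{proof}

We recover $P$ from $L(P)$ by $O(\log^2n)$ extensions, each with kernel or
quotient $C_p$. By \lemref{extensions},
\begin{equation}
\label{fibre}
\mbox{each Lie ring is $L(P)$ for at most $p^{O(\log^4n)}$ groups $P$ of order
$p^n$.}
\end{equation}

\begin{lem}
\label{lower}
Let $h\geq1$, with $h\geq2$ if $p=2$. There are at least $p^{2rh\alpha}$ groups
of order $p^{2rh}$ and $\omega$-rank at most $r$.
\end{lem}

\begin{proof}
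Let $A=(\Z/p^{2h}\Z)^r$, choose $b_{ij}\in p^hA$ for $i<j$, and define a group
$G$ on $A$ by
\[
x\cdot y=x+y+\sum_{i<j}x_iy_jb_{ij}.
\]
The subgroup $p^hA$ is central, with basis $e_i^{p^h}$, and $[e_i,e_j]=b_{ij}$.
For odd $p$ the group $G$ is regular and $|G:G^p|=p^r$. For $p=2$ it is powerful
with $r$ generators, so it has rank $r$ by \cite[Theorem 2.9]{ddms}. In both
cases $\omega(G)=r$.

The array $(b_{ij})$ is determined by $G$ and the cosets of the $e_i$ modulo
$p^hA$. So each isomorphism class arises from at most $p^{r^2h}$ of the
$p^{hr\binom r2}$ arrays.
\end{proof}

\begin{proof}[Proof of \thmref{pgroups}]
The upper bound follows from \eqref{fibre} and \thmref{lie}. For the lower bound
we may assume $n>2r$. Put $h=\lceil n/2r\rceil$, and take a quotient of order
$p^n$ of each group in \lemref{lower}. By \lemref{extensions}, each quotient
occurs at most $p^{O(\log^2n)}$ times.

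By \eqref{fibre} and \propref{weighted}, the groups with
$\delta(L(P))>C'\log^4n$ are negligible in comparison with this lower bound, if
$C'$ is large enough in terms of $r$. For the remaining groups, \eqref{deep}
shows that the ideal $[L',L]$ of $L=L(P)$ has order $p^{O(\log^4n)}$. Replacing
$Y$ by the preimage of this ideal gives a section of class at most $2$.
\end{proof}

For the next section we need to know that large coprime actions are rare. Let
$\kappa(P)$ be the greatest value of $\len{[P,H]}$, where $H$ runs over the
$p'$-subgroups of $\Aut(P)$.

\begin{lem}
\label{kappa}
Suppose that $p>r+1$ and $\omega(P)\leq r$. Then
\[
\kappa(P)\leq4\sqrt r\,\tau(L(P))+O(\log^4n).
\]
If also $p>n$, then the Lie ring $L$ attached to $P$ by the Lazard
correspondence has additive rank at most $r$, and
$\kappa(P)\leq4\sqrt r\,\tau(L)$.
\end{lem}

\begin{proof}
In the Lazard case $|L/pL|=|P:P^p|\leq p^r$. Let $L$ be either ring, and write
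$L=C_L(H)\oplus U$, where $U=\sum_{\gamma\in H}(\gamma-1)L$. The sum of the
Brauer characters of the composition factors of $U$ has mean zero on $H$. So for
some $\gamma\in H$ at most half of the eigenvalues equal $1$, and therefore
$\len U\leq2\tau(L)$.

Since $[C_L(H),U]\subseteq U$, the group $I=U+[U,U]$ is an ideal, and $H$ is
trivial on $L/I$. Now $[U,U]$ is a quotient of $\bigwedge^2U$, so
\[
\omega_j([U,U])\leq\min(r,\omega_j(U)^2)\leq\sqrt r\,\omega_j(U).
\]
Hence $\len I\leq4\sqrt r\,\tau(L)$. In the Lazard case $[P,H]\leq I$, and we
are done.

Now let $L=L(P)$, and let $g\in P$ act on $L$ as $1+y$. Then $y$ is nilpotent,
and by the Cayley--Hamilton theorem $\Z_p[y]$ is spanned by
$1,y,\ldots,y^{r-1}$, with $y^r\in p\Z_p[y]$. As $p\geq r+2$, the binomial
theorem gives $(1+y)^q=1+qy_1$ with $y_1\in y+y^2\Z_p[y]$. So
$\Z_p[y_1]=\Z_p[y]$, and $q^r(1+y)$ is a polynomial in $(1+y)^q$ over $\Z_p$.
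But $g^q\in X$ normalizes $I$. Thus the ideal $J=\sum_gI^g$ satisfies
$q^rJ\subseteq I$, and $\len J\leq\len I+O(\log n)$.

Factor out the preimage of $J$ in $P$. Then $H$ centralizes $X$, and hence so
does $M=[P,H]$. With $t=\len{P:X}$ we get $\len{M:Z(M)}\leq t$, and so
$\len{M'}\leq t^2$. Also $M=[M,H]$, so $H$ has no non-trivial fixed point on
$M/M'$, and $M\cap X\leq M'$. Therefore $\len M\leq t+t^2=O(\log^4n)$.
\end{proof}

Let $f(p^n)$ be the number of groups of order $p^n$ and $\omega$-rank at most
$r$, and put $Z_p(s)=\sum_{n\geq0}f(p^n)p^{-ns}$. By \thmref{pgroups}, this
series converges for $s>\alpha$.

\begin{cor}
\label{local}
For $p>r+1$ we have
\begin{gather*}
f(p^{2r})p^{-2r\sigma}=p^{-1}+O(p^{-2}),\qquad
\sum_{n\neq0,2r}f(p^n)p^{-n\sigma}=O(p^{-2}),\\
\sum_{\omega(P)\leq r,\ \kappa(P)>0}p^{\,r^{5/4}\kappa(P)}|P|^{-\sigma}
=O(p^{-2}).
\end{gather*}
\end{cor}

\begin{proof}
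We have $4r^{7/4}+2\leq cr^2$. By \lemref{kappa}, \eqref{fibre} and
\propref{weighted}, the sum of $p^{r^{5/4}\kappa(P)}|P|^{-\sigma}$ over all our
groups of order $p^n$ is at most $p^{-n/2r+O(\log^4n)}$. So there is
$n_0=n_0(r)$ such that the orders with $n>n_0$ contribute $O(p^{-2})$ to both
sums.

For $n\leq n_0$ we may assume $p>n_0$, and use the Lazard correspondence. By
\lemref{kappa} and \propref{weighted}, the rings with $\delta+\tau\geq1$
contribute $O(p^{-2})$. These include all those with $\kappa>0$. The other rings
have $n=2rh$, and contribute $O(p^{-h})$. For $h=1$ use \eqref{first} and
\lemref{lower}.
\end{proof}

\section{Regular Sylow subgroups and the proof of \thmref{main}}

In this section $G$ is a finite group with $\omega(G)\leq r$. The word
``bounded'' means bounded in terms of $r$, and $C$ denotes a bounded quantity.
The constants implied by $O(r)$ are absolute. Let $\pi$ be the set of primes
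$p\leq r+1$. We use the following known results.

\begin{enumerate}[{F}-1]
\item If every Sylow subgroup of a finite group has $r$ generators, then the
group has $r+1$ generators \cite{guralnick,lucchini}.
\item Every finite group is generated by two conjugate soluble subgroups
\cite{ag}, and hence by a soluble subgroup and one further element.
\item A completely reducible soluble subgroup of $\GL_d(p)$ has order at most
$p^{3d}$ \cite{palfy,wolf}. The irreducible subgroups of $\GL_d(p)$ with $k$
generators form at most $p^{c_0kd}$ conjugacy classes, where $c_0$ is absolute
\cite{jp}.
\item A $p$-group $P$ with $|P:P^p|<p^p$ is regular \cite{hall2}. If a Sylow
$p$-subgroup $P$ of $G$ is regular, then
$G/O^p(G)\cong N_G(P)/O^p(N_G(P))$ (Wielandt, see \cite[IV.8]{huppert}).
\item There are at most two simple groups of each order. If $S$ is non-Abelian
simple and $\omega(S)\leq r$, then $S$ has bounded order, or is of Lie type with
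bounded Lie rank over a field of bounded degree. So $\Out(S)$ and the Schur
multiplier of $S$ have bounded order. Also either $|S|$ is bounded, or
$|S|\leq|S|_\ell^3$ for some prime $\ell\notin\pi$. These facts are read off
from the classification.
\end{enumerate}

For $p\notin\pi$ let $P_p$ be a Sylow $p$-subgroup of $G$, and put
$R_p=P_p\cap O^p(G)$. Write $N_G(P_p)=P_pH$, where $H$ is a $p'$-group. By F-4
we have $|R_p|=|[P_p,H]|$, and so
\begin{equation}
\label{focal}
|R_p|\leq p^{\kappa(P_p)}.
\end{equation}
Put $m=\prod_{p\notin\pi}p^{\kappa(P_p)}$.

Let $N$ consist of the elements of $G$ which centralize every Abelian chief
factor that is a $\pi$-group, and induce inner automorphisms on every
non-Abelian chief factor. A non-Abelian chief factor has at most $r$ simple
direct factors, since these have even order. So by F-5, $N$ is an intersection
of normal subgroups of bounded index. By F-1, $|G:N|$ is bounded. Define
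\[
B=G\Big/\bigcap_{p\in\pi}O^p(N),\qquad
Y=\bigcap_{p\in\pi}O^p(N)\cap\bigcap_{p\notin\pi}O^p(G).
\]
The group $B$ is the fibre product over $G/N$ of the groups $G/O^p(N)$ with
$p\in\pi$. So \lemref{extensions} and \thmref{pgroups} give
\begin{equation}
\label{base}
\sum_B|B|^{-s}<\infty\qquad(s>\alpha),
\end{equation}
where the sum is over all the groups $B$ which can occur.

\begin{lem}
\label{small}
In a chief series of $G$ through $Y$, at most $r$ of the factors below $Y$ are
non-Abelian, and the product of their orders is at most $Cm^3$. The product of
the orders of the Abelian $\pi$-factors below $Y$ is bounded. In particular
$|Y|_\pi\leq Cm^3$ and $|Y|\leq Cm^4$.
\end{lem}

\begin{proof}
Let $T$ be the direct product of the non-Abelian factors below $N$ in a chief
series through $N$. Conjugation gives a homomorphism $N\rightarrow T$. It is
onto, because each term of the series centralizes the factors above it and
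induces all inner automorphisms of the factor just below it. Its kernel $D$ is
soluble. Thus $T$ has at most $r$ simple direct factors. Each of them is a
composition factor of $O^\ell(G)$ for every $\ell$, so $|T|\leq Cm^3$ by F-5 and
\eqref{focal}.

Let $p\in\pi$. The group $D$ centralizes its chief factors of $p$-power order,
so it is $p$-nilpotent. Modulo $O_{p'}(D)$ it is a $p$-group centralized by
$O^p(N)$. The image of $O^p(N)$ is then a perfect central extension of $T$. By
F-5 the kernel of this extension has bounded order. This proves the second
assertion, and the last follows from \eqref{focal}.
\end{proof}

\begin{propn}
\label{sylow}
Given the groups $B$ and $P_p$ $(p\notin\pi)$, there are at most
$C|B|^{1/4r}m^{O(r)}$ possibilities for $G$.
\end{propn}

\begin{proof}
A {\bf labelling} of a quotient of $G$ is a family of homomorphisms $\phi_p$
from $P_p$ onto a Sylow $p$-subgroup, for $p\notin\pi$. Each $\phi_p$ is taken
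up to conjugacy. We construct $G$, labelled by embeddings, through a sequence of
labelled quotients.

The $\pi'$-part of $|B|$ is bounded, so $B$ has boundedly many labellings. A
normal subgroup of $P_p$ is built up by central steps of order $p$, with fewer
than $p^r$ choices at each step. So by \eqref{focal} there are at most $m^r$
choices for the subgroups $R_p$. These data determine the labelled group $G/Y$.
Indeed, $G/Y$ is the subgroup of $B\times\prod_pP_p/R_p$ generated by the
$\pi$-elements of $B$ and the elements $(\phi_p(x),xR_p)$ with $x\in P_p$.

We now descend a chief series from $Y$ to $1$. By an easy induction, at most
$z^2$ sequences of integers greater than $1$ have product at most $z$. So there
are at most $Cm^8$ choices for the sequence of orders of the factors. Suppose
that a labelled quotient $\overline G$ is known, and let $M$ be the next factor.
Up to conjugacy, $\phi_p$ has at most $|M|_p^r$ lifts to a given extension of
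$\overline G$ by $M$, since we may fix the Sylow subgroup containing the image.
Over all the steps, the lifts therefore account for at most $|Y|^r$ choices. It
remains to count the extensions, and there are three cases.

\begin{enumerate}
\item $M$ is non-Abelian. By F-5 its order leaves boundedly many choices for
$M$. The extension is determined by a homomorphism
$\overline G\rightarrow\Out(M)$, and there are boundedly many of these. This
case occurs at most $r$ times.

\item $M$ is a $p$-group with $p\in\pi$. By \lemref{small} this case occurs
boundedly often. There are boundedly many actions of $\overline G$ on $M$.
Restrict $H^2(\overline G,M)$ to a Sylow $p$-subgroup, and use the bound on
relations from the start of Section 3. This shows that these steps together give
at most $C|G|_\pi^{1/4r}\leq C|B|^{1/4r}m$ choices.

\item $M$ has order $p^d$ with $p\notin\pi$, so that $d\leq r$. The kernel $K_1$
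of the lift of $\phi_p$ has index $p^d$ in $K_0=\ker\phi_p$. There are at most
$p^{rd}$ choices for it, and we identify $M$ with $K_0/K_1$. The action of
$\phi_p(P_p)$ on $M$ is then known.

By F-2 and Hall's theorem on soluble groups, $\overline G$ is generated by
$\phi_p(P_p)$, a soluble $p'$-subgroup $S$ and one more element. We fix these in
advance. The extra element can act in at most $p^{d^2}$ ways. By F-1 and F-3,
$S$ has at most $p^{O(r)e}$ irreducible modules of dimension $e$ over $\F_p$. So
by Maschke's theorem $S$ can act on $M$ in at most $p^{O(r)d}$ ways.

Once the action is known, the class of the extension in $H^2(\overline G,M)$ is
determined by its restriction to $\phi_p(P_p)$. That restriction is the class of
$P_p/K_1$. So this step gives at most $|M|^{O(r)}$ choices.
\end{enumerate}

Multiplying these bounds and using \lemref{small} gives the result.
\end{proof}

Call $G$ {\bf reduced} if no non-trivial Sylow subgroup of $G$ is a direct
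factor. Let $\nu(G)$ be the number of primes dividing $|G|$.

\begin{propn}
\label{reduced}
The sum $\sum2^{\nu(G)}|G|^{-\sigma}$, taken over the reduced groups of
$\omega$-rank at most $r$, is finite.
\end{propn}

\begin{proof}
Fix $B$, and fix those $P_\ell$ $(\ell\notin\pi)$ with $\kappa(P_\ell)>0$. This
fixes $m$. Let $p\notin\pi$ be any other prime dividing $|G|$. By \eqref{focal},
$G$ is $p$-nilpotent. As $G$ is reduced, $P_p$ is not normal, and so it acts
non-trivially on some chief factor $M$. We may take $M$ inside the nilpotent
residual $\bigcap_\ell O^\ell(G)$.

If $M$ is an Abelian $\pi$-group then $p$ is bounded. If $M$ is non-Abelian then
it is a $p'$-group, so $p$ divides $|\Out(M)|$ and is again bounded. Otherwise
\eqref{focal} shows that $p$ divides $|\GL_d(\ell)|$ for some $\ell\notin\pi$,
where $d=\min(r,\kappa(P_\ell))$. So $p$ lies in a set of primes which is
determined by the fixed data, and whose product is at most $Cm^r$.

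By \corref{local}, $2Z_p(\sigma)\leq p$ for all but boundedly many $p$. Summing
over the groups $P_p$ for these primes therefore costs a factor of at most
$Cm^r$. We also have $|G|\geq C^{-1}|B|\prod_{p\notin\pi}|P_p|$. For large $r$,
all the powers of $m$ which have appeared, including those of \propref{sylow},
have product at most $m^{r^{5/4}}$. So our sum is at most
\[
C\sum_B|B|^{-\sigma+1/4r}\prod_{\ell\notin\pi}
\Bigl(1+\sum_{\kappa(P)>0}\ell^{\,r^{5/4}\kappa(P)}|P|^{-\sigma}\Bigr),
\]
where the inner sum is over $\ell$-groups of $\omega$-rank at most $r$. This is
finite by \eqref{base} and \corref{local}.
\end{proof}

\begin{proof}[Proof of \thmref{main}]
Every finite group is uniquely the direct product of a reduced group $G_0$ and a
nilpotent group of coprime order. Put $u_p(s)=1-p^{-2r(s-\alpha)}$. Then, as
formal Dirichlet series,
\[
\sum_{\omega(G)\leq r}|G|^{-s}=\zeta(2r(s-\alpha))\,\Theta(s),
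\]
where
\[
\Theta(s)=\sum_{G_0}|G_0|^{-s}\prod_{p\,\mid\,|G_0|}u_p(s)
\prod_{p\,\nmid\,|G_0|}u_p(s)Z_p(s).
\]
By \corref{local}, the absolute values of the terms of $u_p(s)Z_p(s)$ at
$s=\sigma$ have sum $1+O(p^{-2})$. With \propref{reduced}, this shows that
$\Theta(s)=\sum_k\theta_kk^{-s}$ converges absolutely at $s=\sigma$.

The number of our groups of order at most $x$ is
\[
\sum_k\theta_k\sum_{j^{2r}\leq x/k}j^{2r\alpha}.
\]
The inner sum is at most $(x/k)^\sigma$, and for fixed $k$ it is asymptotic to
$(x/k)^\sigma/(2r\sigma)$. By dominated convergence we obtain the asymptotic
formula, with
\[
C_r=\frac{\Theta(\sigma)}{2r\sigma}.
\]
Each $G_0$ makes a positive contribution to $\Theta(\sigma)$, and the same
argument applies when $G_0$ is restricted to any given set of reduced groups.
The nilpotent groups are those with $G_0=1$. The insoluble groups are those with
$G_0$ insoluble, and $G_0=A_5$ is one such. Both proportions therefore tend to
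positive limits.
\end{proof}

\end{document}
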